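\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Ins}{\mathcal{I}}

\title{The Erd\H{o}s--Lov\'asz Tihany Conjecture\\ fails in a linear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $(s,t)$-splittable if it has two vertex-disjoint subgraphs
of chromatic numbers $s$ and $t$. The Erd\H{o}s--Lov\'asz Tihany
Conjecture asserts that every graph $G$ with $\omega(G)<\chi(G)=s+t-1$
is $(s,t)$-splittable. We show that this is false whenever $s\ge2$ and
$t\ge10s+15$, and hence for a positive proportion of all pairs $(s,t)$.
More strongly, for every $k\ge36$ there are infinitely many
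non-complete $k$-chromatic graphs in which the deletion of any vertex
set of chromatic number $r\le(k-14)/11$ lowers the chromatic number by
exactly $r$. Our counterexamples contain $K_s$, and among such graphs
the bound on $t$ is best possible up to a constant factor.
\end{abstract}

\section{Introduction}

However the vertex set of a complete graph is divided into two parts,
the chromatic numbers of the parts add up to that of the whole graph.
A conjecture of Erd\H{o}s and Lov\'asz~\cite{Erdos}, dating from the
Tihany colloquium of 1966, says that every other critical graph can be
divided with a surplus, and that the chromatic numbers of the two parts
can be prescribed.

\begin{conjecture}[Erd\H{o}s--Lov\'asz Tihany Conjecture]\label{conj}
Let $s,t\ge2$, and let $G$ be a graph with $\omega(G)<\chi(G)=s+t-1$.
Then $G$ is \emph{$(s,t)$-splittable}, that is, some $X\subseteq V(G)$
satisfies $\chi(G[X])\ge s$ and $\chi(G-X)\ge t$.
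\end{conjecture}

By symmetry one may take $s\le t$. Through the work of Brown and
Jung~\cite{BJ}, Mozhan~\cite{Mozhan} and Stiebitz~\cite{St87,St88}, the
conjecture is known for the six pairs $(2,2)$, $(2,3)$, $(2,4)$,
$(3,3)$, $(3,4)$ and $(3,5)$. The case $s=2$ is the Double-Critical
Graph Conjecture. Kawarabayashi, Pedersen and Toft~\cite{KPT} studied
what a counterexample to this case must look like; they showed that it
is $6$-connected, and that it has a $K_k$ minor if its chromatic number
$k$ is at most $7$. For general $s$ and $t$, Conjecture~\ref{conj} holds
for line graphs of multigraphs~\cite{KS}, for quasi-line graphs and
graphs of independence number two~\cite{BKPS}, and for even-hole-free
graphs~\cite{Song26}. Stiebitz~\cite{St17} obtained a relaxation in
which one of the two chromatic numbers is replaced by the colouring
number. Longbrake and Tariq~\cite{LT} proved the conjecture for
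$t\le s+2$ under the assumption that $G$ contains $K_s$. Further
results are collected in the survey~\cite{Survey}.

Our main result, Theorem~\ref{th:main}, is that for all $s\ge2$ and
$k\ge11s+14$ there are infinitely many non-complete $k$-chromatic
graphs $G$ such that
\begin{equation}\label{eq:main}
\chi(G[X])+\chi(G-X)=k\quad\text{for every }X\subseteq V(G)
\text{ with }\chi(G[X])\le s .
\end{equation}
Consequently, Conjecture~\ref{conj} is false for every pair with
$t\ge10s+15$. Thus the failure is not confined to very unbalanced
splittings: it occurs for a positive proportion of all pairs, and a
single $k$-chromatic graph is a counterexample for linearly many values
of $s$. Since the graphs contain $K_s$, the theorem of Longbrake and
Tariq shows that, among graphs containing $K_s$, the least $t\ge s$ for
which the conjecture fails is of order exactly $s$. We do not decide
the range $s\le t\le10s+14$.

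The idea is as follows. Put $b=10s+14$. In
Sections~\ref{sec:construction} and~\ref{sec:basic} we turn a Boolean
formula into a graph $G$. A colouring of $G$ with fewer than $b+s$
colours will yield a satisfying assignment, which in turn spells out
the names of a set $X$ of vertices with $\chi(G[X])\ge s$. The colouring
is then forced to spend $b$ colours in a way that is of no use to $X$,
and this is impossible. Once $X$ is deleted, the same assignment gives
a $b$-colouring. The difficulty is that the formula must be able to
name \emph{every} $s$-critical subgraph, including those which meet the
part of $G$ representing the formula itself. In Section~\ref{sec:small}
we prove that the order of these subgraphs is bounded in terms of $s$
alone, whatever the formula is. This allows the formula to be chosen in
Section~\ref{sec:chromatic}, and the conclusions are drawn in
Section~\ref{sec:main}.

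Some ingredients are familiar. Encoding satisfiability by colourings
goes back to Karp~\cite{Karp}. We use that an independent set in the
direct product of two complete graphs lies in a row or a column;
compare Greenwell and Lov\'asz~\cite{GL}. The self-reference is in the
spirit of Kleene's recursion theorem and of the fixed-point tile sets
of Durand, Romashchenko and Shen~\cite{DRS}. The only external result
needed for Theorem~\ref{th:main} is the Cook--Levin
construction~\cite{Cook}.

\section{Notation}\label{sec:notation}

Graphs are finite and simple, colourings are proper, and
$[n]=\{1,\dots,n\}$. When the graph $G$ is understood, we speak of
colourings of a vertex set $X$ and write $\chi(X)$ for $\chi(G[X])$. A
graph is \emph{critical} if the deletion of any vertex lowers its
chromatic number.

We fix $s\ge2$. A quantity is \emph{bounded} if it is at most a
function of $s$, and implied constants depend only on $s$. The integer
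$n$ is always sufficiently large in terms of $s$.

Let $B_0,B_1,B_2,B_3$ be disjoint sets, indexed modulo $4$, with
$|B_0|=2s+1$ and $|B_1|=|B_2|=|B_3|=s+2$. The elements of their union
$B$ are called \emph{sites}. Put
\[
b=2|B|=10s+14,\qquad T=4\binom{2s+1}{s+2}+4 .
\]
A \emph{time} is a residue modulo $T$. For every time $\tau$ choose a
set $P_\tau\subseteq B_\tau$ of $s+2$ sites, in such a way that
$P_4,P_8,\dots,P_{T-4}$ are all the $(s+2)$-subsets of $B_0$. Then every
site lies in some $P_\tau$, and
\begin{equation}\label{eq:cut}
\text{every set of at most $s-1$ sites is disjoint from $P_c$ for some
time $c\ne0$.}
\end{equation}

\section{The graph of a formula}\label{sec:construction}

Every vertex $v$ of our graph will have a \emph{list} $L(v)$ of one or
two sites. There are two kinds of vertices, \emph{control vertices} and
\emph{gates}. Some vertices of each kind are \emph{mobile}. A mobile
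vertex has a time $\tau$, a \emph{home} in $P_\tau$, a
\emph{destination} in $P_{\tau+1}$, a \emph{row} in $[n]\times[2]$, and
a \emph{target}, which is a set of vertices. Its list consists of its
home and its destination.

\paragraph{The network.}
Let $\Phi$ be a formula in conjunctive normal form in which every
clause has one, two or three literals and every variable occurs at most
three times. Its set of variables is required to include the
\emph{signal variables}
\[
y(\pi,j,p,\varepsilon)\qquad(\pi,j,p\in[n],\ \varepsilon\in\{0,1\}).
\]
The intended meaning is that machine number $\pi$ is running and that
the $p$th bit of its $j$th instruction is $\varepsilon$.

The \emph{network} of $\Phi$ is an auxiliary graph, whose vertices and
edges we call \emph{junctions} and \emph{links}. A junction has a time
and one, two or three \emph{inlets}, and every link at the junction
enters it through one of the inlets. The junctions of time $0$ are the
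following:
\begin{itemize}
\item for each variable, a junction with a positive and a negative
inlet;
\item for each clause, a junction with one inlet for each literal;
\item for each signal variable $y$ and all $i\in[2]$, $g\in P_0$,
$x\in P_1$, a \emph{port junction} $Q(y,i,g,x)$ with two inlets.
\end{itemize}
For every occurrence of a variable in a clause, add a path from the
positive or negative inlet of the variable, according to the sign of
the occurrence, to the corresponding inlet of the clause. For every
port junction $Q(y,i,g,x)$, add a path from the negative inlet of $y$
to the first inlet of $Q(y,i,g,x)$. Each of these paths has $T$ links.
Its inner junctions are new and have the times $1,\dots,T-1$ in order,
and each of them has two inlets, one for each of its links.

We call $\Phi$ \emph{admissible} if the network has at most
$2^{\sqrt n}$ junctions. We assume this and number the junctions
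consecutively.

\paragraph{Control vertices.} These are of three types.
\begin{itemize}
\item[(C1)] For each junction $Q$ of time $\tau$ with $d$ inlets and
each $x\in P_\tau$, there are \emph{local vertices} $q_0,\dots,q_d$ of
$(Q,x)$, all with list $\{x\}$.
\item[(C2)] For each link $e$, joining junctions $Q$ and $Q'$ of times
$\tau$ and $\tau+1$, and all $x\in P_\tau$, $x'\in P_{\tau+1}$, there is
a vertex $(e,x,x')$ with list $\{x,x'\}$. It is \emph{attached} to
$(Q,x)$ and to $(Q',x')$, at the inlets used by $e$.
\item[(C3)] For each port junction $Q=Q(y,i,g,x)$, where
$y=y(\pi,j,p,\varepsilon)$, there is a mobile vertex, called a
\emph{port} of $y$, with time $0$, home $g$, destination $x$ and row
$(\pi,i)$. It is attached to $(Q,g)$ at the second inlet. Its target is
given below.
\end{itemize}
The \emph{cell} $(Q,x)$ at the site $x$ consists of its local vertices
and the vertices attached to it. Its \emph{cell edges} are $q_0q_d$
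and, for each $l\in[d]$, all edges from $q_{l-1}$ and $q_l$ to the
vertices attached at the $l$th inlet.

Each control vertex is identified with its \emph{name}. This records
its list; for each of the at most two cells containing it, the site,
the number, time and number of inlets of the junction, and the role of
the vertex in the cell; and, for a port, the data $y,i,g,x$. We write
these names as binary strings of length $\lambda=\lceil3\sqrt n\rceil$.

\paragraph{Instructions.}
Put $\ell=\lceil2n/5\rceil$. In (I1) and (I2) below, $\tau$ is a time,
$x\in P_\tau$ and $i\in[2]$. An \emph{instruction} is one of the
following.
\begin{itemize}
\item[(I1)] A \emph{cell instruction} $(\tau,x,i,Q,Z)$, where
$Q\le2^{\sqrt n}$ is a positive integer and $Z$ is a set of at most
$n^{1/3}$ binary strings of length $\lambda$.
\item[(I2)] A \emph{line instruction} $(\tau,x,i,f,u)$, where $f$ and
$u$ are integers with $0\le f<3n^22^\ell$ and $0\le u<2^\ell$.
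\item[(I3)] A \emph{claim} $(z,\varepsilon)$, where $z$ is a binary
string of length $\lambda$ and $\varepsilon\in\{0,1\}$. For a claim we
set $\tau=0$.
\end{itemize}
The claim $(z,1)$ is \emph{true} if $z$ is the name of a control
vertex, and $(z,0)$ is true if it is not. An instruction can be written
down with $4n/5+o(n)$ bits. We fix such an encoding, padded to exactly
$n$ bits, and write $\sigma[p]$ for the $p$th bit of the instruction
$\sigma$. The set of instructions does not depend on $\Phi$.

\paragraph{Gates.}
For all $\pi,j\in[n]$ and every instruction $\sigma$, with time $\tau$,
take a complete binary tree $\mathcal T(\pi,j,\sigma)$. Its height $H$
is the least integer with $2^H\ge n$ and $H\equiv\tau-1\pmod T$. The
leaves have height $0$, and the two children of a node are said to be
on \emph{sides} $1$ and $2$. Label the leaves from left to right with
the variables
\[
y(\pi,j,1,\sigma[1]),\ \dots,\ y(\pi,j,n,\sigma[n]),
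\]
repeated cyclically. The other nodes carry gates.
\begin{itemize}
\item[(G1)] A node of height $h$, where $1\le h<H$, on side $i$ has one
gate for each $g\in P_h$ and $x\in P_{h+1}$. This gate is mobile, with
time $h$, home $g$, destination $x$ and row $(\pi,i)$. Its target
consists of the gates of the parent node that have home $x$.
\item[(G2)] If $\sigma=(\tau,x,i,\dots)$ is a cell or line instruction,
the root has one gate for each $g\in P_H$. This gate is mobile, with
time $H$, home $g$, destination $x$ and row $(\pi,i)$. These $s+2$ gates
form a \emph{root set} for $\sigma$. They have a common target, given
below.
\item[(G3)] If $\sigma$ is a false claim, the root has one gate for
each $g\in P_H$. This gate has time $H$, home $g$ and list $\{g\}$, and
it is not mobile. If $\sigma$ is a true claim, the root has no gates.
\end{itemize}
The gates of the trees $\mathcal T(\pi,\cdot,\cdot)$ and the ports of
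the variables $y(\pi,\cdot,\cdot,\cdot)$ form \emph{machine} $\pi$.

The \emph{name} of a gate $v$ records $\pi,j,\sigma$, its node, its
home and its destination, if any. This takes $n+O(\log n)\le3\ell$
bits. We pad the name to $3\ell$ bits and read it as three integers
$0\le v_0,v_1,v_2<2^\ell$. For every $\pi\in[n]$ and every gate $v$, put
\[
f_\pi(v)=v_0+\pi v_1+\pi^2v_2 .
\]
The remaining targets can now be specified.
\begin{itemize}
\item[(T1)] The target of the port of $Q(y,i,g,x)$ consists of the
gates with home $x$ of all nodes of height $1$ whose child on side $i$
is labelled $y$.
\item[(T2)] The target of a root set for $(\tau,x,i,Q,Z)$ consists of
the vertices of the cell $(Q,x)$ whose names are in $Z$, provided that
$Q$ is the number of a junction of time $\tau$. Otherwise it is empty.
\item[(T3)] The target of a root set for $(\tau,x,i,f,u)$ in machine
$\pi$ consists of all gates $v$ \emph{outside} machine $\pi$ that have
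time $\tau$ and home $x$ and satisfy $f_\pi(v)=f$ and $v_i=u$.
\end{itemize}

\paragraph{Edges.}
The graph $G=G(n,\Phi)$ has the control vertices and the gates as its
vertices. Its edges are
\begin{itemize}
\item[(E1)] all pairs of vertices with disjoint lists;
\item[(E2)] all pairs of mobile vertices with the same destination,
different homes and different rows;
\item[(E3)] all pairs $wv$ such that $w$ is mobile, $v$ is in the
target of $w$, and the home of $w$ is not in $L(v)$;
\item[(E4)] all cell edges.
\end{itemize}

\section{Basic properties of the graph}\label{sec:basic}

In this section and the next, $\Phi$ is any admissible formula. For a
site $x$, let $V_x$ be the set of vertices with $x$ in their lists. The
mobile vertices with destination $x$ are the \emph{guests} at $x$, and
the other members of $V_x$ are the \emph{residents} at $x$. Thus a
resident at $x$ is either a gate with home $x$ or a member of exactly
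one cell at $x$.

\begin{proposition}\label{prop:basic}
Every independent set of $G$ is contained in some $V_x$. Moreover, the
following hold for every site $x$.
\begin{itemize}
\item[\textnormal{(a)}] Two guests at $x$ are adjacent if and only if
they have different homes and different rows. The guests at $x$ in an
independent set all have the same home or all have the same row.
\item[\textnormal{(b)}] The only edges between residents at $x$ are the
edges of the cells at $x$.
\item[\textnormal{(c)}] A guest $w$ and a resident $v$ at $x$ are
adjacent if and only if $v$ is in the target of $w$ and the home of $w$
is not in $L(v)$. The second condition always holds if $v$ is a gate.
\item[\textnormal{(d)}] The target of a guest at $x$ of time $\tau-1$
is a set of gates with home $x$ and time $\tau$, or a subset of a cell
$(Q,x)$ with $Q$ of time $\tau$.
\item[\textnormal{(e)}] If two guests at $x$ have the same row and
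their targets share a gate, then their targets are equal.
\end{itemize}
\end{proposition}

\begin{proof}
The lists of an independent set intersect pairwise, by (E1). Every list
of size two has one site in $B_0\cup B_2$ and one in $B_1\cup B_3$, so
no three lists form a triangle. Hence the lists have a common site.

Statement (d) is immediate from the definitions; in particular, the
target of a guest at $x$ consists of residents at $x$. Every cell edge
has a local end, so a cell edge within $V_x$ belongs to a cell at $x$
and joins two residents. This gives the first part of (a). For the
second part, if two non-adjacent guests have different homes, then they
have the same row, and every guest of another row is adjacent to one of
them.

A mobile resident at $x$ has home $x$, so (E2) and (E3) give no edge
between residents. This proves (b). For (c), let $x\in B_l$. The home
of $w$ lies in $B_{l-1}$, while the destination of $v$, if any, lies in
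$B_{l+1}$. Hence $w$ is not in the target of $v$, rule (E2) does not
apply, and the home of $w$ is not in $L(v)$ when $v$ is a gate.

For (e), let the row be $(\pi,i)$ and let $v$ be the common gate. If
$v$ is outside machine $\pi$, both targets are given by (T3), with data
determined by $v$. If $v$ is in machine $\pi$ and its node has height
$1$, both are given by (T1), with the same variable. Otherwise both
consist of the gates with home $x$ of the node of $v$.
\end{proof}

Given a colouring of a subset of $V(G)$, we may therefore assign to
each colour a site $x$ such that its colour class lies in $V_x$. We
then speak of a colour \emph{at} $x$, and say that the vertices of this
colour are \emph{placed at} $x$. A mobile vertex is \emph{away} if it
is placed at its destination, and \emph{at home} otherwise.

\begin{proposition}\label{prop:cell}
A subset of a cell that contains all its local vertices is
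$2$-colourable if and only if, for some inlet, it contains no vertex
attached at that inlet.
\end{proposition}

\begin{proof}
One vertex from each of the $d$ inlets forms, with the local vertices,
a cycle of length $2d+1$. If the $l$th inlet is not represented, give
$q_0,\dots,q_{l-1}$ one colour and $q_l,\dots,q_d$ the other. The two
neighbours of each remaining vertex then have the same colour.
\end{proof}

Let $X$ be a set of at most $n^{1/3}$ vertices, disjoint from machine
$\pi$. For a site $x$ and $i\in[2]$, let $\Ins_{x,i}(\pi,X)$ consist of
\begin{itemize}
\item the line instruction $(\tau,x,i,f_\pi(v),v_i)$ for each gate
$v\in X$ with home $x$, where $\tau$ is the time of $v$;
\item the cell instruction $(\tau,x,i,Q,Z)$ for each cell $(Q,x)$ that
meets $X$, where $\tau$ is the time of $Q$ and $Z$ is the intersection;
\item one fixed cell instruction of the form
$(\tau,x,i,1,\emptyset)$.
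\end{itemize}
By Proposition~\ref{prop:basic}(b), every connected set of residents at
$x$ in $X$ lies in the target of the root sets, in machine $\pi$, for
one of these instructions. The next proposition says that these root
sets can deprive $X$ of one colour.

\begin{proposition}\label{prop:save}
Consider a colouring of a set containing $X$, with $\mu$ colours at
$x$. Suppose that, for every $\sigma\in\Ins_{x,i}(\pi,X)$, some root
set for $\sigma$ in machine $\pi$ has more than $\mu$ vertices placed
at $x$. Let $\Gamma$ be the set of colours at $x$ that appear on two
guests of row $(\pi,i)$ with different homes. Then
$\Gamma\ne\emptyset$, and the vertices of $X$ with colours in $\Gamma$
form a $(|\Gamma|-1)$-colourable set.
\end{proposition}

\begin{proof}
The members of a root set have distinct homes. Thus a colour at $x$
outside $\Gamma$ appears at most once on each of the given root sets,
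and each of them has more than $|\Gamma|$ vertices with colours in
$\Gamma$. Since $\Ins_{x,i}(\pi,X)$ is not empty, neither is $\Gamma$.

Let $X'$ be the set of vertices of $X$ with colours in $\Gamma$. By
Proposition~\ref{prop:basic}(a), every guest with a colour in $\Gamma$
has row $(\pi,i)$. Hence $X'$ consists of residents at $x$, and each
component $C$ of $G[X']$ lies in the target of one of the given root
sets, say $R$.

Suppose that all colours of $\Gamma$ appear on $C$, and choose one
vertex of $C$ of each colour. Their lists contain at most $|\Gamma|$
sites other than $x$. So some $w\in R$ with a colour in $\Gamma$ has
its home in none of these lists. By (E3), $w$ is adjacent to all the
chosen vertices, a contradiction. Thus every component of $G[X']$
misses a colour of $\Gamma$.
\end{proof}

\section{Critical subgraphs of chromatic number at most $s$}
\label{sec:small}

Fix $r\le s-1$. A \emph{label} is a pair $(x,g)$ of sites, or a pair
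$(x,\rho)$ consisting of a site and a row. It \emph{admits} all
residents at $x$, together with the guests at $x$ that have home $g$ or
row $\rho$, respectively. Thus a mobile vertex is admitted as a guest
by exactly two labels, its \emph{home label} and its \emph{row label}.

A \emph{plan} assigns a label to each of $r$ colours. A colouring
\emph{follows} the plan if every vertex is admitted by the label of its
colour; the site of a colour is then taken to be the first entry of its
label. By Proposition~\ref{prop:basic}, every $r$-colouring of a subset
of $V(G)$ follows some plan, and
\begin{equation}\label{eq:guests}
\text{two guests admitted by the same label are never adjacent.}
\end{equation}

\begin{lemma}\label{lem:plan}
There is a number $M_0=M_0(s)$ with the following property. If no
colouring of $A\subseteq V(G)$ follows a given plan, then the same is
true of some subset of $A$ with at most $M_0$ vertices.
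\end{lemma}

\begin{proof}
All colourings in this proof are required to follow the plan. We
suppose that every subset of $A$ with at most $M_0$ vertices has a
colouring, where $M_0$ is specified below, and we colour $A$. Let $S$
be the set of sites of the colours. By~\eqref{eq:cut}, there is
$c\in[T-1]$ with $P_c\cap S=\emptyset$.

\medskip\noindent\emph{Units.}
Delete all junctions of time $c$ from the network. For each remaining
component, the union of the cells of its junctions is called a
\emph{control unit}. Every gate is a \emph{unit} by itself. The units
are disjoint. They cover all vertices except the local vertices of the
deleted junctions, and these are not in $A$, since the plan admits none
of them.

Every path of the network has lost an inner junction. So a component
consists of one junction of time $0$ and segments of the at most
$3+2(s+2)^2$ paths at that junction. Consequently every unit has at
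most $m$ vertices, for some $m=m(s)$, and contains at most one mobile
vertex.

If a unit has a mobile vertex, of time $\tau$, let its \emph{level} be
the residue of $\tau-c$ in $\{0,\dots,T-1\}$. Other units have level
$T$. A \emph{predecessor} of a unit $U$ is a mobile vertex whose
destination is in $S$ and whose target meets $U$.

Every predecessor of $U$ lies in a unit of smaller level. This is clear
if $U$ has level $T$. Suppose that $U$ is a mobile gate of time $\tau$
and has a predecessor. Then the home of the gate is in $S$, so
$\tau\ne c$, and the predecessor has time $\tau-1$ by
Proposition~\ref{prop:basic}(d). Finally, if $U$ contains a port, then
it has level $T-c$, and its junctions have the times
$c+1,\dots,T-1,0$. The target of a predecessor lies in a cell at a site
of $S$, hence in a cell of one of these junctions. So the predecessor
has one of the times $c,\dots,T-1$.

\medskip\noindent\emph{Forced vertices.}
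By induction on the level, we declare certain mobile vertices of $A$ to
be \emph{forced}. Let $D(U)$ be the set of forced predecessors of $U$.
A \emph{good colouring for $U$} is a colouring of
$(A\cap U)\cup D(U)$ in which all vertices of $D(U)$ are away. A mobile
vertex of $A\cap U$ is forced if it is away in every good colouring for
$U$.

We claim that there is a set $Y(U)$ of bounded size, with
$A\cap U\subseteq Y(U)\subseteq A$, such that every colouring of $Y(U)$
agrees on $A\cap U$ with a good colouring for $U$. Call two members of
$D(U)$ equivalent if they have the same neighbours in $U$ and are
admitted as guests by the same colours. Choose a representative of each
of the at most $2^{m+s}$ classes. Let $Y(U)$ be the union of $A\cap U$
and the sets $Y(U')$, where $U'$ ranges over the units of the
representatives.

By induction, all representatives are away in any colouring of $Y(U)$.
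Keep the colours on $A\cap U$, and give every member of $D(U)$ the
colour of its representative. By~\eqref{eq:guests}, this is a good
colouring for $U$. If $U$ has level $l$, then $|Y(U)|\le m_l$, where
$m_0=m$ and $m_{l+1}=m+2^{m+s}m_l$. This proves the claim, and we put
$M_0=m_T$.

By our supposition each $Y(U)$ has a colouring. It follows that the
plan contains the home label or the row label of every forced vertex.
It also follows that every unit $U$ has a good colouring $\varphi_U$.
We choose $\varphi_U$ so that a mobile vertex of $A\cap U$ is at home
unless it is forced.

\medskip\noindent\emph{Colouring $A$.}
For every control unit $U$, use $\varphi_U$ on $D(U)$ and on the
vertices of $A\cap U$ that are not forced. These prescriptions do not
overlap: by Proposition~\ref{prop:basic}(d), a predecessor of a control
unit is a predecessor of no other unit.

Divide the remaining forced vertices into \emph{teams}, according to
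their destination, row and target. If the plan contains the home labels
of all members of a team, give each member the first colour that has
its home label. Otherwise the plan contains the common row label of the
team, and we give all members the first colour with that label. The
partial colouring obtained so far is proper, by~\eqref{eq:guests} and
Proposition~\ref{prop:basic}(b),(c).

It remains to colour each gate $v\in A$ that is not forced. We shall
place it at its home $x$. Write $D=D(\{v\})$ and
$\varphi=\varphi_{\{v\}}$. By Proposition~\ref{prop:basic}(b),(c), it
suffices to find a colour at $x$ that we have not used on $D$. Note
that $v$ is adjacent to all of $D$ and that $\varphi$ places $v$ at
$x$. By Proposition~\ref{prop:basic}(e), the set $D$ is a union of
teams, at most one for each row.

If two colours at $x$ have the same label, then the later one is not
used on $D$. So assume that the colours at $x$ have distinct labels,
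and identify them with their labels. There are two cases.
\begin{itemize}
\item[(i)] $\varphi(v)=(x,\rho)$ for a row $\rho$. Then $\varphi$ gives
every member of $D$ of row $\rho$ its home label. Hence the team of row
$\rho$ in $D$, if there is one, has received home labels from us as
well. The colour $(x,\rho)$ is available for $v$.
\item[(ii)] $\varphi(v)=(x,g)$ for a site $g$. We may assume that we
have used this colour on some $w\in D$, say of row $\rho$. Then $(x,g)$
is the home label of $w$, and the team of $w$ has received home labels.
Since $\varphi(w)\ne\varphi(v)$, we have $\varphi(w)=(x,\rho)$. So
$(x,\rho)$ is a colour of the plan, and it is available for $v$.
\end{itemize}
This completes the colouring of $A$.
\end{proof}

The number of plans grows with $n$, because the number of rows does.
Nevertheless, a bounded number of plans is enough.

\begin{theorem}\label{th:small}
There is a number $M=M(s)$, independent of $n$ and $\Phi$, such that
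for every $r\le s-1$, every set $A\subseteq V(G)$ with $\chi(A)>r$ has
a subset $X$ with $|X|\le M$ and $\chi(X)>r$.
\end{theorem}

\begin{proof}
Put $X_0=\emptyset$. Given $X_l$, let $R_l$ be the set of rows of its
mobile vertices. For every plan whose labels involve no rows outside
$R_l$, choose a subset of $A$ as in Lemma~\ref{lem:plan}. Let $X_{l+1}$
be the union of $X_l$ and all these subsets. Then
\[
|X_{l+1}|\le|X_l|+M_0\bigl(|B|^2+|B||X_l|\bigr)^r,
\]
so $X=X_{r+1}$ has bounded size.

Suppose that $X$ has an $r$-colouring. It follows a plan that involves
a set $R$ of at most $r$ rows. Since
$R_0\subseteq\dots\subseteq R_{r+1}$, we have
$R\cap R_l=R\cap R_{l+1}$ for some $l\le r$. A label $(x,\rho)$ of the
plan with $\rho\notin R_l$ therefore admits no guest from $X_{l+1}$.
Replace every such label by $(x,g)$, with $g$ arbitrary. The colouring
of $X_{l+1}$ follows the new plan, which involves only rows of $R_l$.
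This contradicts the choice of $X_{l+1}$.
\end{proof}

\section{The chromatic number of the graph}\label{sec:chromatic}

We now choose $\Phi$. Let $M$ be as in Theorem~\ref{th:small}. Two
features of the construction make it possible for $\Phi$ to speak about
$G(n,\Phi)$.

First, the names of vertices determine everything we need to know about
them. From the name of a vertex one reads off its list, its cells, and,
where applicable, its machine, time, home, destination and row. From
the names of two vertices one decides, by (G1) and (T1)--(T3), whether
one is in the target of the other, and hence whether they are adjacent.
Fix polynomial-time algorithms for these tasks. They do not depend on
$\Phi$. We run them also on strings that are not names of vertices, in
which case their answers are immaterial.

Secondly, the existence of a vertex can be expressed by a claim. A
\emph{potential vertex} is a binary string of length $\lambda$, or the
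name of a gate described in (G1)--(G3), where in (G3) we allow all
claims, true or false. This notion does not depend on $\Phi$. For a set
$X$ of potential vertices, let $\mathcal C(X)$ contain the claim
$(z,1)$ for every string $z\in X$ of length $\lambda$, and the claim
$(z,1-\varepsilon)$ for every root gate in $X$ of a claim
$(z,\varepsilon)$. Then
\begin{equation}\label{eq:claims}
X\subseteq V(G)\quad\Longleftrightarrow\quad
\text{all claims in $\mathcal C(X)$ are true.}
\end{equation}

Let $\pi\in[n]$, and let $X$ be a set of at most $M$ potential
vertices. Call $(\pi,X)$ \emph{suitable} if, according to the fixed
algorithms, $\chi(X)\ge s$, the set $X$ is disjoint from machine $\pi$,
and $f_\pi$ is injective on the gates of $X$. Put
\[
\Ins(\pi,X)=\mathcal C(X)\cup
\bigcup_{x\in B,\ i\in[2]}\Ins_{x,i}(\pi,X).
\]
This set is computed from $\pi$ and the names in $X$, and it has
bounded size. An assignment of the signal variables \emph{announces}
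$(\pi,X)$ if there are instructions $\sigma_1,\dots,\sigma_n$,
repetitions allowed, with $\{\sigma_1,\dots,\sigma_n\}=\Ins(\pi,X)$,
such that
\[
y(\pi',j,p,\varepsilon)\text{ is true}\quad\Longleftrightarrow\quad
\pi'=\pi\text{ and }\sigma_j[p]=\varepsilon .
\]
For large $n$, every suitable pair with $X\subseteq V(G)$ is announced
by some assignment.

\begin{proposition}\label{prop:formula}
For all sufficiently large $n$ there is an admissible formula $\Phi$
such that an assignment of the signal variables extends to a satisfying
assignment of $\Phi$ if and only if it announces a suitable pair.
\end{proposition}

\begin{proof}
The property of announcing a suitable pair was defined without
reference to $\Phi$. It can be checked in time $n^{O(1)}$ from the
witness $\pi,X,\sigma_1,\dots,\sigma_n$, since $|X|$ is bounded. For
any property of bit strings that can be checked in polynomial time from
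a witness of polynomial length, the Cook--Levin
construction~\cite{Cook} gives a formula of polynomial size, with at
most three literals in each clause, whose satisfying assignments
restrict to exactly the strings of a given length with that property.
Take such a formula for the signal variables.

As in~\cite{Tovey}, replace the occurrences of each variable $y$ by new
variables $y_1,\dots,y_d$, and add clauses for the implications
$y\Rightarrow y_1\Rightarrow\dots\Rightarrow y_d\Rightarrow y$. Now
every variable occurs at most three times. The network of the resulting
formula has $n^{O(1)}\le2^{\sqrt n}$ junctions.
\end{proof}

From now on $G=G(n,\Phi)$, with $\Phi$ as in
Proposition~\ref{prop:formula}. Given an assignment, call a node of one
of the trees \emph{true} if all leaves at or below it are labelled with
true variables. If the assignment announces $(\pi,X)$ by means of
$\sigma_1,\dots,\sigma_n$, then the true roots are exactly those of the
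trees $\mathcal T(\pi,j,\sigma_j)$, $j\in[n]$.

\begin{proposition}\label{prop:upper}
If $X\subseteq V(G)$ and $\chi(X)\ge s$, then $\chi(G-X)\le b$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th:small} we may assume that $|X|\le M$. The set $X$
meets at most $M$ machines. For distinct gates $v,v'$, the equation
$f_\pi(v)=f_\pi(v')$ has at most two solutions $\pi$. Since $n>M^2$,
there is a $\pi$ such that $(\pi,X)$ is suitable. Take a satisfying
assignment of $\Phi$ that announces $(\pi,X)$. We colour $G-X$ with the
$b$ colours of $B\times[2]$.

Call the ports of true variables and the gates of true nodes
\emph{active}. They all belong to machine $\pi$. They are all mobile,
since the claims in $\mathcal C(X)$ are true by~\eqref{eq:claims}. Give
an active vertex with destination $x$ and row $(\pi,i)$ the colour
$(x,i)$. This is proper by Proposition~\ref{prop:basic}(a). All other
vertices will be placed at sites where they are residents.

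Consider the control vertices. Each path of the network starts at an
inlet of a variable and thus belongs to a literal. Place every vertex
$(e,x,x')$ of the path at $x$ if the literal is true, and at $x'$ if it
is false. Place local vertices at their sites and inactive ports at
home. Every cell $(Q,x)$ now has an inlet none of whose attached
vertices is placed at $x$:
\begin{itemize}
\item for an inner junction of a path, one of its two inlets;
\item for a variable, the inlet of its false literal;
\item for a clause, the inlet of a true literal;
\item for a port junction of $y$, the first inlet if $y$ is false and
the second if $y$ is true.
\end{itemize}
By Propositions~\ref{prop:basic}(b) and~\ref{prop:cell}, the control
vertices placed at $x$ as residents can be coloured with $(x,1)$ and
$(x,2)$. An active vertex whose target contains a control vertex
belongs to a root set for a cell instruction in $\Ins(\pi,X)$. Its
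target is then a subset of $X$, so no conflict arises in $G-X$.

Finally, let $v\notin X$ be an inactive gate with home $x$. By
Proposition~\ref{prop:basic}(b),(c), we can give it the colour $(x,i)$
unless it lies in the target of an active vertex of row $(\pi,i)$.
Suppose that it does so for both $i=1$ and $i=2$. If $v$ is in machine
$\pi$, then both children of its node are true, so $v$ is active, a
contradiction. If $v$ is outside machine $\pi$, then by (T3) there are
gates $v',v''\in X$ with
\[
f_\pi(v)=f_\pi(v')=f_\pi(v''),\qquad v_1=v'_1,\qquad v_2=v''_2 .
\]
Since $f_\pi$ is injective on the gates of $X$, we have $v'=v''$. The
equations then give $v_0=v'_0$, and so $v=v'\in X$, again a
contradiction.
\end{proof}

\begin{proposition}\label{prop:lower}
The graph $G$ contains $K_b$, and $\chi(G)=b+s$.
\end{proposition}

\begin{proof}
Every site $x$ has a cell, and hence two adjacent vertices with list
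$\{x\}$. Taking one such pair for each site gives a $K_b$. Applying
Proposition~\ref{prop:upper} to $s$ of its vertices shows that
$\chi(G)\le b+s$.

Suppose that $G$ has a colouring with at most $b+s-1$ colours. Assign a
site to each colour, and let $\mu_x$ be the number of colours at $x$.
Then $\mu_x\ge2$ for all $x$, and $\sum_x(\mu_x-2)\le s-1$. Call $x$
\emph{tight} if $\mu_x=2$. For every time $\tau$ and every site
$x\notin P_\tau$, the number of tight sites in $P_\tau$ is at least
\begin{equation}\label{eq:tight}
(s+2)-\bigl(s-1-(\mu_x-2)\bigr)=\mu_x+1\ge3 .
\end{equation}

We first extract a satisfying assignment. Say that a junction of time
$\tau$ \emph{holds} an incident link $e$ if, for every $x\in P_\tau$,
some vertex of $e$ is placed at $x$. Every link $e$ is held by at least
one of its ends, for otherwise some vertex $(e,x,x')$ would be placed
neither at $x$ nor at $x'$. No junction holds a link at each of its
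inlets, by Proposition~\ref{prop:cell} applied at a tight site.
Following a path of the network link by link, we see that its first
junction holds its first link or its last junction holds its last link.

Declare a variable true if its junction holds a link at the positive
inlet. In that case it holds no link at the negative inlet. The
junction of a clause fails to hold one of its links, so the first link
of the corresponding path is held by the variable, and the
corresponding literal is true. Thus $\Phi$ is satisfied, and the
assignment announces a suitable pair $(\pi,X)$.

If $y$ is a true signal variable, then every port junction of $y$ holds
its link. By Proposition~\ref{prop:cell}, every port of $y$ with a
tight home is away. We deduce, by induction on the height, that
\begin{equation}\label{eq:pushed}
\text{a gate of a true node is never placed at its home if that home
is tight.}
\end{equation}
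Indeed, let $v$ be a gate of a true node of height $h$, with a tight
home $x$. Choose distinct tight sites $g_1,g_2\in P_{h-1}$. The child
on side $i$ provides a gate, or a port if $h=1$, with home $g_i$,
destination $x$ and row $(\pi,i)$, whose target contains $v$. Both of
these vertices are placed at $x$, and with $v$ they form a triangle.
Since $\mu_x=2$, the gate $v$ is not placed at $x$.

If a claim in $\mathcal C(X)$ were false, then by (G3) some true root
would have a gate with list $\{g\}$ for a tight site $g$, contrary
to~\eqref{eq:pushed}. Hence $X\subseteq V(G)$, by~\eqref{eq:claims}.
The fixed algorithms are therefore correct on $X$. In particular, $X$
is disjoint from machine $\pi$ and $\chi(X)\ge s$.

Let $x\in B$ and $i\in[2]$. By~\eqref{eq:tight} and~\eqref{eq:pushed},
every instruction in $\Ins_{x,i}(\pi,X)$ has a root set in machine
$\pi$ with more than $\mu_x$ vertices placed at $x$. Let
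$\Gamma_{x,i}$ be the set of colours given by
Proposition~\ref{prop:save}. These $b$ sets are disjoint, by
Proposition~\ref{prop:basic}(a). The part of $X$ with colours in
$\Gamma_{x,i}$ can be recoloured with $|\Gamma_{x,i}|-1$ of these
colours. Doing so for all $x$ and $i$ gives
$\chi(X)\le(b+s-1)-b=s-1$, a contradiction.
\end{proof}

\section{Graphs that cannot be split}\label{sec:main}

To pass from sets of chromatic number $s$ to sets of smaller chromatic
number, we need one more observation about $G$.

\begin{lemma}\label{lem:extend}
If $X\subseteq V(G)$ and $1\le\chi(X)<s$, then there is an independent
set $I$ with $\chi(X\cup I)=\chi(X)+1$.
\end{lemma}

\begin{proof}
Put $r=\chi(X)$. By Theorem~\ref{th:small} we may assume that
$|X|\le M$. Choose a machine $\pi$ disjoint from $X$ and any site $x$.
Let $I$ be the independent set of all guests at $x$ of row $(\pi,1)$.
Suppose that $X\cup I$ has an $r$-colouring, with $\mu$ colours at $x$.
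The $s+2$ members of a root set contained in $I$ have distinct homes,
so at most $r-\mu$ of them are at home. Hence more than $\mu$ are
placed at $x$. Proposition~\ref{prop:save} now gives $\chi(X)\le r-1$,
a contradiction.
\end{proof}

\begin{theorem}\label{th:main}
For all integers $s\ge2$ and $k\ge11s+14$, there are infinitely many
non-complete $k$-chromatic graphs $G$ that contain $K_{k-s}$ and
satisfy
\[
\chi(G-X)=k-\chi(G[X])
\]
for every $X\subseteq V(G)$ with $\chi(G[X])\le s$.
\end{theorem}

\begin{proof}
First let $k=11s+14=b+s$, and take the graph $G$ of
Section~\ref{sec:chromatic}. By Proposition~\ref{prop:lower}, it is
$k$-chromatic and contains $K_{k-s}$. Its order tends to infinity with
$n$, and in particular it is not complete.

Let $\chi(X)=r$, where $1\le r\le s$. By Lemma~\ref{lem:extend}, we can
add $s-r$ independent sets to $X$ so as to obtain a set $X'$ with
$\chi(X')=s$. By Proposition~\ref{prop:upper},
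\[
\chi(G-X)\le\chi(G-X')+s-r\le k-r .
\]
The reverse inequality holds in every $k$-chromatic graph.

For larger $k$, join $G$ completely to a complete graph of order
$k-11s-14$. The chromatic number is additive over complete joins, so
the required properties are preserved.
\end{proof}

\begin{corollary}\label{cor:tihany}
The Erd\H{o}s--Lov\'asz Tihany Conjecture is false for every pair
$(s,t)$ with $s\ge2$ and $t\ge10s+15$. Moreover, for every $k\ge36$
there are infinitely many graphs $G$ with $\omega(G)<\chi(G)=k$ that
are not $(r,k+1-r)$-splittable for any $r$ with $2\le r\le(k-14)/11$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} with $s=\lfloor(k-14)/11\rfloor$. Taking
$X$ to be a single vertex shows that $G$ is critical. As $G$ is not
complete, it does not contain $K_k$. Let $2\le r\le(k-14)/11$. A set
$A$ with $\chi(A)\ge r$ has a subset $X$ with $\chi(X)=r$, and so
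$\chi(G-A)\le\chi(G-X)=k-r$. This proves the second assertion. The
first follows by taking $k=s+t-1$ and $r=s$.
\end{proof}

In particular, all these graphs are double-critical. Among the pairs
with $2\le s\le t\le N$, the proportion covered by
Corollary~\ref{cor:tihany} tends to $1/10$ as $N\to\infty$.

\begin{corollary}
Let $t_0(s)$ be the least $t\ge s$ for which Conjecture~\ref{conj} has
a counterexample containing $K_s$. Then
\[
s+3\le t_0(s)\le10s+15 .
\]
\end{corollary}

\begin{proof}
The graphs of Theorem~\ref{th:main} contain $K_s$, which gives the
upper bound. Longbrake and Tariq~\cite{LT} proved that a graph $G$ with
$s\le\omega(G)<\chi(G)=s+t-1$ is $(s,t)$-splittable if
$s\le t\le s+2$. This is the lower bound.
\end{proof}

We have not tried to optimise the factor $10$. The present method does
not come near the diagonal, however: about $s$ sites are needed to
withstand the additional colours in Proposition~\ref{prop:lower}, and
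about $s$ more are needed for~\eqref{eq:cut}. The six pairs listed in
the introduction all satisfy $t\le2s$. Whether Conjecture~\ref{conj}
holds throughout the range $s\le t\le2s$, or even for $s=t$, remains
open.

\end{document}
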